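\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{THM}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{nota}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\destab}{\mathsf{D}}
\newcommand{\amod}{\mathscr{M}}
\newcommand{\unst}{\mathscr{U}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\field}{\mathbb{F}_p}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\Hloc}{\widehat{\mathsf{H}}}
\newcommand{\st}{\mathrm{St}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
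\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\colim}{colim}

\title[The Segal conjecture for $\pi$-finite spaces]{The Segal conjecture for $\pi$-finite spaces and the derived functors of destabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The action of Lannes' $T$-functor on the derived functors of destabilization is determined for all desuspensions of unstable modules, at every prime. This is used to prove a form of the Segal conjecture in which the classifying space of a finite group is replaced by any $\pi$-finite space, and the sphere by the suspension spectrum of any space of finite type. It follows that connected $p$-finite spaces are determined by their stable homotopy types.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and write $\destab_s$ for the left derived functors of destabilization, which go from modules over the Steenrod algebra $\cala$ to unstable modules. Lannes and Zarati \cite{LZ} ($p=2$) and Zarati \cite{Z} ($p$ odd) calculated $\destab_s(\Sigma^{-t}M)$ for $M$ unstable and $t<s$, and were led to a weak form of the Segal conjecture for elementary abelian groups; see \cite{HSN} for a later development. The full conjecture concerns all $t$, and requires the effect of Lannes' functor $T$ on these modules. Understanding that effect is among the stated motivations of Powell's construction \cite{P} of a chain complex for the functors $\destab_s$.

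This paper solves the algebraic problem and deduces a Segal conjecture in which both the source and the target are general spaces.

A space is \emph{$\pi$-finite} if it has finitely many components and finitely many non-trivial homotopy groups, all finite. It is \emph{$p$-finite} if these are moreover $p$-groups. A space has \emph{finite type} if its mod $p$ cohomology is finite in each degree. Write $\sph[X]$ for the $p$-completion of $\Sigma^\infty_+X$.

For a local system $X$ of spaces or spectra on a space $B$, let $\Gamma(B;X)$ denote its sections. This is a mapping space (or spectrum) when $X$ is constant, and is the homotopy fixed point object $X^{hG}$ when $B=BG$. If $B$ is connected with fundamental group $G$ and $K\leq G$, the associated covering space is written $B_K$; its group of deck transformations is $WK=N_G(K)/K$.

\begin{THM}\label{THM:main}
Let $B$ be a connected $\pi$-finite space and $X$ a local system of $p$-finite spaces on $B$. There is an equivalence, natural in $X$,
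\[
\bigoplus_{(K)}\sph\big[\Gamma(B_K;X)_{hWK}\big]\ \simeq\ \Gamma(B;\sph[X]),
\]
where the sum runs over the conjugacy classes of $p$-subgroups $K$ of $\pi_1B$.
\end{THM}

Taking $B=BG$ and $X$ a point gives Carlsson's theorem \cite{C} in its $p$-completed form; that theorem is not used in the proof. At the other extreme, if $B$ is simply connected, the statement is that stabilization commutes with mapping spaces:
\[
\sph[\Map(B,X)]\simeq F(\Sigma^\infty_+B,\sph[X]).
\]

The finiteness condition on the homotopy groups of $X$ can be removed. A \emph{$p$-profinite model} of a local system $X$ is a cofiltered system of maps $X\to X_i$ to local systems of $p$-finite spaces, such that $\colim_iH^*(X_{i,b})\cong H^*(X_b)$ for all $b\in B$. Models always exist. For constant $X$, Sullivan's $p$-profinite completion is one.

\begin{THM}\label{THM:finite_type}
Let $B$ be a connected $\pi$-finite space and $X$ a local system of spaces of finite type on $B$, with $p$-profinite model $\{X_i\}$. Then
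\[
\Gamma(B;\sph[X])\ \simeq\ \bigoplus_{(K)}\lim_i\,\sph\big[\Gamma(B_K;X_i)_{hWK}\big].
\]
This spectrum is connective. Its group $\pi_0$ is the free pro-$p$ abelian group on the profinite set $\coprod_{(K)}\lim_i\big(\pi_0\Gamma(B_K;X_i)/WK\big)$.
\end{THM}

Thus, after completion, every stable map from a $\pi$-finite space to a space of finite type is assembled from transfers and unstable maps. The following is an application.

\begin{THM}\label{THM:rigidity}
\
\begin{enumerate}
\item Connected $p$-finite spaces with equivalent suspension spectra are homotopy equivalent.
\item For $A$ a finite abelian $p$-group and $n\geq2$, the ring of homotopy classes of endomorphisms of $\sph[K(A,n)]$ is the monoid ring $\zed_p[\End A]$. In particular, $\Sigma^\infty K(\zed/p,n)$ is a wedge of exactly $p-1$ indecomposable spectra.
\end{enumerate}
\end{THM}

For classifying spaces of $p$-groups, the first statement is Nishida's theorem \cite{N}. The second shows that, for $n\geq2$, all stable splittings of $K(A,n)$ come from idempotents of the monoid ring, the method used for $n=1$ in \cite{HK}.

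The algebraic result is as follows. Here $T_V$ is Lannes' functor associated to an elementary abelian $p$-group $V$, and $T=T_{\zed/p}$.

\begin{THM}\label{THM:algebra}
For an unstable module $M$ and integers $s,t$, there is an isomorphism, natural in $M$,
\[
T\destab_s(\Sigma^{-t}M)\cong\destab_s(\Sigma^{-t}TM)\oplus\destab_{s-1}\big(\Sigma^{1-t}H^*B\zed/p\otimes M\big).
\]
More generally, writing $c(W)$ for the codimension of a subgroup $W\leq V$,
\[
T_V\destab_s(\Sigma^{-t}M)\cong\bigoplus_{W\leq V}\destab_{s-c(W)}\big(\Sigma^{c(W)-t}H^*B(V/W)\otimes T_WM\big).
\]
\end{THM}

Dualizing in degree zero gives
\[
\Ext_\cala^{s,t}(M,H^*BV)\cong\bigoplus_{W\leq V}\Ext_\cala^{s-c(W),\,t-c(W)}\big(H^*B(V/W)\otimes T_WM,\field\big).
\]
For finite $M$, this is the additive content of the calculation of Adams, Gunawardena and Miller \cite{AGM}.

Several cases of Theorems \ref{THM:main} and \ref{THM:finite_type} are known. When $B=BG$, these include the case of a point \cite{LDMA,AGM,C}, of the classifying space of a finite group \cite{LMM}, of free loop spaces and related function complexes \cite{C2}, and of $p$-fold products with the cyclic action \cite{LNR,NS}. The stable cohomotopy of Eilenberg--MacLane spaces was calculated by Lee \cite{Lee}. The idea that the $T$-functor gives a proof of the Segal conjecture for elementary abelian groups is due to Lannes (cf.\ the calculations of \cite{GLZ}), and no priority is claimed for the topological statement when such a group acts trivially. I know of no earlier treatment of general $X$ for general finite groups, or of general $\pi$-finite $B$.

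\bigskip
{\bf Outline of the proof:}
Let $\Hloc$ be the Tate cohomology of $\zed/p$. For $M$ unstable, there is a natural surjection $\Sigma\Hloc\otimes M\to TM$. After suspending $2k$ times, the calculation of Lannes and Zarati shows that it induces isomorphisms on all the functors $\destab_s$ in degrees below $4k$. Each desuspension costs only one degree, so it induces isomorphisms everywhere. This way of exploiting connectivity is modelled on the proof of the main theorem of \cite{P}, which credits Singer and Zarati.

Together with Lannes' theorem, this gives $\sph[X]^{t\zed/p}\simeq\sph[X^{h\zed/p}]$ for every $p$-finite space $X$ with an action of $\zed/p$. The class of $p$-finite spaces is closed under both homotopy orbits and homotopy fixed points. Hence the result can be iterated along a central series, much as in the unstable argument of Dwyer and Zabrodsky \cite{DZ}. This treats finite groups.

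For $B=K(\zed/p,2)$, the result for $\zed/p$ is applied along the fibres of the path fibration. This settles the case of coinduced local systems. The general case follows by cosimplicial descent, and Postnikov induction completes the proof.

\bigskip{\bf Organization of the paper:}
Section \ref{sect:prelim} collects the algebraic background, and Theorem \ref{THM:algebra} is proved in Section \ref{sect:algebra}. Section \ref{sect:limits} establishes a convergence result for suspension spectra. Finite groups are treated in Section \ref{sect:groups} and simply connected spaces in Section \ref{sect:sc}. Theorems \ref{THM:main}, \ref{THM:finite_type} and \ref{THM:rigidity} are deduced in Section \ref{sect:proofs}.

\section{Preliminaries}\label{sect:prelim}

Cohomology is taken with coefficients in $\field$. The category of all graded $\cala$-modules is written $\amod$, and that of unstable modules $\unst$.

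\begin{nota}
Put $C=\zed/p$ and $\HH=H^*BC$, with $u$ the generator of degree one and $v=\beta u$. When $p=2$, read $\beta=Sq^1$ and $P^i=Sq^{2i}$. Let $V_s=C^s$, and let $\omega_s\in H^*BV_s$ be the product of the classes $\beta\chi$, for $0\neq\chi\in H^1BV_s$.
\end{nota}

\subsection{Destabilization and the Singer functors}

The functor $\destab=\destab_0:\amod\to\unst$ is left adjoint to the inclusion; set $\destab_s=0$ for $s<0$. The degree zero part of $\destab N$ is that of $\field\otimes_\cala N$. Hence the degree zero part of $\destab_s(\Sigma^{-t}N)$ is the degree $t$ part of $\Tor_s^\cala(\field,N)$.

\begin{theorem}[\cite{LZ,Z}; see also {\cite[Sections 5, 6, 10]{P}}]\label{thm:singer}
There are exact functors $R_s:\unst\to\unst$, commuting with direct sums, and natural inclusions $R_sM\subset(H^*BV_s)^{GL_s}\otimes M$ such that:
\begin{enumerate}
\item $\destab_s(\Sigma^{1-s}M)\cong\Sigma R_sM$, naturally in $M$;
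\item $R_s(\Sigma^{2k}M)=\Sigma^{2k}\omega_s^kR_sM$ for $k\geq0$;
\item $R_1M$ lies in the $\HH$-submodule of $\HH\otimes M$ generated by the total Steenrod powers $\st_1(x)$, $x\in M$.
\end{enumerate}
\end{theorem}

The total power $\st_1$ is multiplicative up to sign. For $\chi\in H^1BV$, one has $\st_1(\chi)=\chi(\chi+u)$ if $p=2$. If $p$ is odd, then up to sign
\begin{equation}\label{eqn:st}
\st_1(\chi)=v^{(p-3)/2}(v\chi-u\,\beta\chi),\qquad \st_1(\beta\chi)=(\beta\chi)^p-v^{p-1}\beta\chi .
\end{equation}

For $M$ unstable, $s\geq1$ and $k\geq0$, Theorem \ref{thm:singer} gives
\begin{equation}\label{eqn:Ds}
\destab_s(\Sigma^{2k}M)\cong\Sigma^{2k+1}\omega_s^kR_s(\Sigma^{s-1}M).
\end{equation}
This is an exact functor of $M$, and it vanishes in degrees below $4k$.

\begin{lemma}\label{lem:desuspend}
Let $N\in\amod$. If all the modules $\destab_s(\Sigma N)$ vanish in degrees below $d$, then all the modules $\destab_sN$ vanish in degrees below $d-1$.
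\end{lemma}

\begin{proof}
There is an exact sequence
\[
\Sigma^{-1}\destab_s(\Sigma N)\to\destab_sN\to\Sigma^{-1}\Phi\destab_{s-1}(\Sigma N),
\]
where $\Phi$ is the Frobenius functor \cite[Section 10]{P}. At any prime, it is obtained by applying the short exact sequences $0\to\Phi F(n+1)\to F(n+1)\to\Sigma F(n)\to0$ of free unstable modules to a free resolution of $N$. The functor $\Phi$ does not lower the connectivity of an unstable module.
\end{proof}

\subsection{Lannes' functors}

The functor $T_V:\unst\to\unst$ is left adjoint to $H^*BV\otimes-$; thus $T_{V_n}=T^n$. The following properties are standard \cite{L,S}.
\begin{enumerate}
\item[(T1)] $T$ is exact and commutes with direct sums, tensor products and suspension. The natural projection $TM\to M$ is an isomorphism if $M$ is finite.
\item[(T2)] $TH^*BV\cong\prod_{\lambda\in V}H^*BV$, compatibly with automorphisms of $V$ and with the K\"unneth isomorphism. The projection in (T1) is the component $\lambda=0$.
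\item[(T3)] Let $\HH\text{-}\unst$ be the category of $\HH$-modules in $\unst$. The left adjoint $\Fix$ of $\HH\otimes-:\unst\to\HH\text{-}\unst$ is exact, and $\Fix(\HH\otimes M)=TM$.
\item[(T4)] Every unstable module embeds in a direct sum of modules $H^*BV\otimes J$, with $J$ a finite unstable module \cite{LS}.
\end{enumerate}

\begin{lemma}\label{lem:thom}
Let $0\neq\chi\in H^1BV$ and let $N$ be an $\cala$-submodule of $(\beta\chi)^kH^*BV$. If $\chi(\lambda)=0$, then the image of $TN$ in the component $\lambda$ of $TH^*BV$ vanishes in degrees below $2k$.
\end{lemma}

\begin{proof}
By the K\"unneth isomorphism, one may assume that $V=C$, $\lambda=0$ and $N\subset v^k\HH$. By naturality, the projection $T\HH\to\HH$ carries $TN$ into $N$.
\end{proof}

\section{The functor $T$ and the derived functors of destabilization}\label{sect:algebra}

\subsection{The comparison morphism}

Put $\Hloc=\HH[v^{-1}]$ and let $\HH_*$ be the dual of $\HH$, which lies in non-positive degrees. Singer's residue $\partial:\Sigma\Hloc\to\field$, the coefficient of $uv^{-1}$, is $\cala$-linear (see \cite{AGM} or \cite[Section 5]{P}). The pairing $(a,b)\mapsto\partial(ab)$ gives a short exact sequence in $\amod$:
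\[
0\to\Sigma\HH\to\Sigma\Hloc\to\HH_*\to0 .
\]

\begin{lemma}\label{lem:TD}
For $N\in\amod$, there is a natural isomorphism $\destab_s(\HH_*\otimes N)\cong T\destab_sN$.
\end{lemma}

\begin{proof}
An unstable module $M$ is bounded below, so that $\Hom_\cala(\HH_*\otimes N,M)\cong\Hom_\cala(N,\HH\otimes M)$. This proves the case $s=0$. The general case follows, since $T$ is exact and $\HH_*\otimes-$ is exact and preserves free modules.
\end{proof}

There is therefore a natural long exact sequence
\begin{equation}\label{eqn:les}
\cdots\to\destab_s(\Sigma\HH\otimes N)\to\destab_s(\Sigma\Hloc\otimes N)\to T\destab_sN\stackrel{\delta}{\to}\destab_{s-1}(\Sigma\HH\otimes N)\to\cdots .
\end{equation}

For $M$ unstable, let $\varepsilon_M$ be the composite surjection
\[
\varepsilon_M:\Sigma\Hloc\otimes M\to\HH_*\otimes M\to\destab(\HH_*\otimes M)=TM .
\]
In terms of the unit $\eta:M\to\HH\otimes TM$, it is given by $a\otimes x\mapsto(\partial\otimes1)(a\cdot\eta(x))$. It commutes with suspension of $M$.

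\subsection{Connectivity estimates}

\begin{lemma}\label{lem:onto}
For $M$ unstable, $\delta:T\destab_1M\to\Sigma\HH\otimes M$ is surjective.
\end{lemma}

\begin{proof}
It suffices to show that $\Sigma y$ maps to zero in $\destab(\Sigma\Hloc\otimes M)$, for each $y\in\HH\otimes M$. Let $q$ be a power of $p$ with $2q>|y|+1$ and put $z=v^{-(p-1)q}y$. The total reduced power of $v^{-(p-1)q}$ is
\[
v^{-(p-1)q}\big(1+v^{(p-1)q}\big)^{1-p}.
\]
Since $P^qy=0$, the Cartan formula gives $P^qz=y$. But $\Sigma z$ has negative degree, so it vanishes in every unstable quotient.
\end{proof}

\begin{proposition}\label{prop:range}
Let $M$ be unstable and $k\geq1$. In degrees below $4k$:
\begin{enumerate}
\item $T\destab_s(\Sigma^{2k}M)=0$ for $s\geq2$;
\item $\delta:T\destab_1(\Sigma^{2k}M)\to\Sigma\HH\otimes\Sigma^{2k}M$ is bijective.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eqn:Ds} and (T1), $T\destab_s(\Sigma^{2k}M)$ embeds in
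\[
\Sigma^{2k+1}T(\omega_s^kH^*BV_s)\otimes T\Sigma^{s-1}M .
\]
If $s\geq2$, each $\lambda\in V_s$ is annihilated by some $\chi\neq0$, and $\beta\chi$ divides $\omega_s$. By Lemma \ref{lem:thom}, $T(\omega_s^kH^*BV_s)$ vanishes in degrees below $2k$. This proves (1).

For (2), only injectivity is at issue, by Lemma \ref{lem:onto}. The source and target of $\delta$ are exact functors of $M$ which commute with direct sums. Hence injectivity in the given range passes to submodules, extensions and direct sums. By (T4), and filtering $J$ by degree, it suffices to treat $M=\Sigma^jH^*BV$.

In this case write $\omega_1^kR_1M=\Sigma^jN$, where $N\subset v^kH^*B(C\times V)$. Let $\mathsf A$ be the group of automorphisms of $C\times V$ of the form
\[
(\lambda,w)\mapsto(c\lambda,\,w+\lambda w_0),\qquad c\in\field^\times,\ w_0\in V.
\]
The elements of $N$ are $\mathsf A$-invariant. Indeed, those automorphisms with $w_0=0$ fix $N$ because $R_1M\subset\HH^{GL_1}\otimes M$. Those with $c=1$ fix $\HH$ and send $\chi\in H^1BV$ to $\chi+\chi(w_0)u$. By \eqref{eqn:st}, its analogue for $p=2$ and multiplicativity, they fix the total powers $\st_1(x)$, so Theorem \ref{thm:singer}(3) applies.

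It follows that $TN$ lies in the $\mathsf A$-invariants of
\[
\prod_{(\lambda,w)\in C\times V}H^*B(C\times V).
\]
By Lemma \ref{lem:thom}, its components with $\lambda=0$ vanish in degrees below $2k$. The group $\mathsf A$ permutes the other components transitively. So, in degrees below $2k$, $TN$ embeds in a single copy of $H^*B(C\times V)$.

Now $T\destab_1(\Sigma^{2k}M)=\Sigma^{2k+1+j}TN$, while the target of $\delta$ is $\Sigma^{2k+1+j}H^*B(C\times V)$. In each degree below $4k$, the dimension of the source is therefore at most that of the target, which is finite. As $\delta$ is surjective, it is bijective there.
\end{proof}

\subsection{The algebraic results}

\begin{theorem}\label{thm:epsilon}
For $M$ unstable and all $s,t$, the morphism $\varepsilon_M$ induces an isomorphism
\[
\destab_s\big(\Sigma^{1-t}\Hloc\otimes M\big)\cong\destab_s(\Sigma^{-t}TM).
\]
\end{theorem}

\begin{proof}
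Consider \eqref{eqn:les} with $N=\Sigma^{2k}M$, in degrees below $4k$. For $s\geq1$, the terms $\destab_s(\Sigma\HH\otimes N)$ vanish by \eqref{eqn:Ds}. By Proposition \ref{prop:range}, $\destab_s(\Sigma\Hloc\otimes N)$ then vanishes for $s\geq1$, and maps isomorphically to $TN$ for $s=0$. Moreover $\destab_s(TN)=\destab_s(\Sigma^{2k}TM)$ vanishes in this range for $s\geq1$, again by \eqref{eqn:Ds}.

Thus, if $E$ is the kernel of $\varepsilon_M$, all the modules $\destab_s(\Sigma^{2k}E)$ vanish in degrees below $4k$. For $2k+t\geq0$, Lemma \ref{lem:desuspend} shows that all the modules $\destab_s(\Sigma^{-t}E)$ vanish in degrees below $2k-t$. Since $k$ can be taken arbitrarily large, they are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:algebra}]
The isomorphism of Theorem \ref{thm:epsilon} factors as
\[
\destab_s(\Sigma^{1-t}\Hloc\otimes M)\to T\destab_s(\Sigma^{-t}M)\to\destab_s(\Sigma^{-t}TM),
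\]
by the definition of $\varepsilon_M$ and Lemma \ref{lem:TD}. So the first arrow is a naturally split monomorphism for all $s$. Hence \eqref{eqn:les}, for $N=\Sigma^{-t}M$, breaks into naturally split short exact sequences. This is the first assertion.

By (T1) and (T2), $T(\HH^{\otimes c}\otimes M')$ is a sum of $p^c$ copies of $\HH^{\otimes c}\otimes TM'$. By induction on $n$, the module $T^n\destab_s(\Sigma^{-t}M)$ is therefore a sum of $g(n,c)$ copies of $\destab_{s-c}(\Sigma^{c-t}\HH^{\otimes c}\otimes T^{n-c}M)$, for $0\leq c\leq n$, where
\[
g(n+1,c)=p^cg(n,c)+g(n,c-1).
\]
This is the recursion for the number of subgroups of codimension $c$ in $V_n$.
\end{proof}

For $L\in\HH\text{-}\unst$, the unit of the adjunction in (T3) and the residue give a natural morphism
\[
\varepsilon^L:\Sigma L[v^{-1}]\to\Sigma\Hloc\otimes\Fix L\stackrel{\partial\otimes1}{\longrightarrow}\Fix L .
\]
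For $L=\HH\otimes M$, this is $\varepsilon_M$.

\begin{corollary}\label{cor:fix}
For every $L\in\HH\text{-}\unst$, $\varepsilon^L$ induces an isomorphism on $\Tor_*^\cala(\field,-)$, hence on $\Ext^{*,*}_\cala(-,\field)$.
\end{corollary}

\begin{proof}
For $L=\HH\otimes M$, take the degree zero part of Theorem \ref{thm:epsilon}. Any $L$ is a quotient of $\HH\otimes L$, so it has a left resolution by objects of this form. Localization and $\Fix$ are exact, and the result follows by comparing the hyperhomology spectral sequences.
\end{proof}

\section{Suspension spectra and limits}\label{sect:limits}

From now on, limits, colimits and fibres are understood in the $\infty$-categorical sense. A local system on $B$ is a functor from $B$ to spaces or to $p$-complete spectra, and $\sph[-]$ is applied fibrewise.

\subsection{Local systems}

For $f:B\to B'$, restriction $f^*$ has a right adjoint $f_*$. The fibre of $f_*X$ at $b\in B'$ is $\Gamma(f^{-1}(b);X)$. The counit $f^*f_*X\to X$ induces a natural map
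\[
\alpha_f:\sph[f_*X]\to f_*\sph[X].
\]
These maps are compatible with composition, in the sense that $\alpha_{gf}=g_*(\alpha_f)\circ\alpha_g$. The fibre of $\alpha_f$ at $b$ is the corresponding map for $f^{-1}(b)\to*$. When $B'$ is a point, the map is written
\[
\alpha_B:\sph[\Gamma(B;X)]\to\Gamma(B;\sph[X]).
\]

The following facts are standard consequences of Postnikov induction. The $p$-finite spaces have finite type, and are closed under finite limits and under homotopy orbits by finite $p$-groups. If $B$ is $\pi$-finite and the fibres of $X$ are $p$-finite and $m$-truncated, then $\Gamma(B;X)$ is $p$-finite and $m$-truncated.

\subsection{Convergence}

Write $C^*(Y)$ for the $E_\infty$-algebra of mod $p$ cochains on $Y$.

\begin{lemma}\label{lem:limit}
Let $Y\to Y_i$ be a cone on a diagram of spaces, all of finite type. If $\colim_iC^*(Y_i)\to C^*(Y)$ is an equivalence, the colimit being formed in $H\field$-modules, then $\sph[Y]\to\lim_i\sph[Y_i]$ is an equivalence.
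\end{lemma}

\begin{proof}
Dualizing shows that $E\wedge Y_+\to\lim_iE\wedge Y_{i+}$ is an equivalence for $E=H\field$. The same then holds for $E=\tau_{\leq n}(\sph/p)$, which is a finite extension of suspensions of $H\field$. For any space $Z$, the spectrum $\sph/p\wedge Z_+$ is the limit over $n$ of $\tau_{\leq n}(\sph/p)\wedge Z_+$. Hence the map of the statement is an equivalence mod $p$, and both of its terms are $p$-complete.
\end{proof}

The next result belongs to the circle of convergence theorems of Bousfield \cite{B} and Shipley \cite{Sh}.

\begin{proposition}\label{prop:tot}
Let $Y^\bullet$ be a cosimplicial object in $m$-truncated $p$-finite spaces. Then $\sph[\Tot Y^\bullet]\to\Tot\sph[Y^\bullet]$ is an equivalence.
\end{proposition}

\begin{proof}
A finite $p$-group acts nilpotently on any $\field$-vector space. By Dwyer's convergence theorem for the Eilenberg--Moore spectral sequence \cite{D} (see also \cite{DAG}), $C^*$ therefore carries pullbacks of $p$-finite spaces to pushouts of $E_\infty$-algebras. It follows that it carries finite limits to finite colimits.

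The partial totalization $\Tot_sY^\bullet$, the limit over $\Delta_{\leq s}$, is a finite limit. Since the spaces are $m$-truncated, it agrees with $\Tot Y^\bullet$ for large $s$. Thus $\Tot Y^\bullet$ is $p$-finite, and in $E_\infty$-algebras
\[
C^*(\Tot Y^\bullet)\simeq\colim_s\ \colim_{\Delta_{\leq s}^{\mathrm{op}}}C^*(Y^\bullet)\simeq\colim_{\Delta^{\mathrm{op}}}C^*(Y^\bullet).
\]
Geometric realizations of $E_\infty$-algebras are formed in the underlying modules, so Lemma \ref{lem:limit} applies.
\end{proof}

\section{Finite groups}\label{sect:groups}

\subsection{The group of order $p$}

Three known results are required.

First, let $X$ be a $p$-finite space with an action of $C$. The evaluation map $BC\times X^{hC}\to X_{hC}$ induces an isomorphism
\begin{equation}\label{eqn:lannes}
\Fix H^*(X_{hC})\cong H^*(X^{hC}).
\end{equation}
This is the relative form \cite[Section 4]{L} of Lannes' theorem that $TH^*Y\cong H^*\Map(BC,Y)$ for $p$-finite $Y$; see also \cite{M}.

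Second, let $\xi$ be a faithful complex character of $C$. The Tate spectrum of a spectrum $E$ with $C$-action is naturally the limit of the tower $\Sigma(S^{-k\xi}\wedge E)_{hC}$ \cite[Theorem 16.1]{GM}.

Third, consider a tower $\{E_k\}$ of spectra, each bounded below and with mod $p$ cohomology of finite type. There is a natural strongly convergent spectral sequence \cite{CMP}, \cite[Proposition 2.2]{LNR}
\[
\Ext_\cala^{*,*}\big(\colim_kH^*E_k,\field\big)\Rightarrow\pi_*\big(\lim_kE_k\big)^\wedge_p .
\]

\begin{proposition}\label{prop:Cp}
For $X$ a $p$-finite space with an action of $C$, the composite
\[
\sph[X^{hC}]\stackrel{\alpha_{BC}}{\longrightarrow}\sph[X]^{hC}\to\sph[X]^{tC}
\]
is an equivalence.
\end{proposition}

\begin{proof}
Put $Z=X^{hC}$, with the trivial action, and $L=H^*(X_{hC})$. Before completion, the composite is the limit of the maps
\[
\Sigma^\infty_+Z\to\Sigma(S^{-k\xi})_{hC}\wedge Z_+\to\Sigma(S^{-k\xi}\wedge X_+)_{hC}.
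\]
Here the first arrow is induced by the unit of $\sph^{tC}$, and the second by the equivariant map $Z\to X$. By the Thom isomorphism, the colimit of the induced maps in cohomology is
\[
\Sigma L[v^{-1}]\to\Sigma\Hloc\otimes H^*Z\to H^*Z .
\]
The left hand arrow is the localization of the morphism induced by evaluation. The right hand arrow is a non-zero multiple of $\partial\otimes1$, because the unit of $H\field^{tC}$ is non-zero and $\Sigma\Hloc$ has dimension one in degree zero.

By \eqref{eqn:lannes}, the composite is thus a non-zero multiple of $\varepsilon^L$. By Corollary \ref{cor:fix}, the map from the constant tower $\Sigma^\infty_+Z$ induces an isomorphism of $E_2$-terms. Hence it induces an equivalence of $p$-completed limits.
\end{proof}

\subsection{Finite $p$-groups}

Genuine equivariant spectra are used here, as in \cite{LMS}. Call a $G$-space $Y$ \emph{cofree} if $Y^K\to Y^{hK}$ is an equivalence for all $K\leq G$. Any space $X$ with $G$-action is the underlying space of the cofree $G$-space $\Map(EG,X)$.

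Suppose that $C$ is a central subgroup of order $p$ in $G$, and put $Q=G/C$. Let $E\mathcal F$ be the universal space for the family of subgroups which meet $C$ trivially. The isotropy separation sequence and the Adams isomorphism \cite[II.7, II.9]{LMS} give a cofibre sequence of $Q$-spectra
\begin{equation}\label{eqn:isotropy}
\Sigma^\infty_Q\big((E\mathcal F\times Y)/C\big)_+\to(\Sigma^\infty_GY_+)^C\to\Sigma^\infty_Q(Y^C)_+ .
\end{equation}

\begin{lemma}\label{lem:cofree}
If $Y$ is a cofree $G$-space, then $Y^C$ and $(E\mathcal F\times Y)/C$ are cofree $Q$-spaces. Their underlying spaces are $Y^{hC}$ and $Y_{hC}$ respectively.
\end{lemma}

\begin{proof}
Let $C\leq K\leq G$. For the first space, use that $(Y^{hC})^{h(K/C)}\simeq Y^{hK}$.

For the second, the group $C$ acts freely on $E\mathcal F\times Y$. If the $C$-orbit of a point is fixed by $K/C$, the stabilizer of this point in $K$ is a complement $K'$ to $C$. As $C$ is central, $K'$ depends only on the orbit. Hence
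\[
\big((E\mathcal F\times Y)/C\big)^{K/C}=\coprod_{K'}\big(E\mathcal F^{K'}\times Y^{K'}\big)/C\simeq\coprod_{K'}(Y^{K'})_{hC}.
\]
For $Y$ a point, this is $\coprod_{K'}BC$. That is also the space of sections of $BK\to B(K/C)$, which is the homotopy fixed point space. So $E\mathcal F/C$ is cofree.

In general, project to $E\mathcal F/C$. On the fibres over the component $K'$, the map from fixed points to homotopy fixed points is $Y^{K'}\to Y^{hK'}$, which is an equivalence.
\end{proof}

\begin{theorem}\label{thm:pgroup}
Let $G$ be a finite $p$-group and $Y$ a cofree $G$-space whose underlying space is $p$-finite. Then $(\Sigma_G^\infty Y_+)^G\to(\Sigma_G^\infty Y_+)^{hG}$ is a $p$-adic equivalence.
\end{theorem}

\begin{proof}
Write $E=\Sigma^\infty_GY_+$. Suppose first that $G=C$. The map is one of cofibre sequences which is the identity on $E_{hC}$. On the cofibres it is the map $\Sigma^\infty_+Y^C\to E^{tC}$ induced by the inclusion of the fixed points. As $Y^C\simeq Y^{hC}$, this is a $p$-adic equivalence by Proposition \ref{prop:Cp}.

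For general $G\neq1$, choose a central subgroup $C$ of order $p$ and use induction on the order of $G$. By Lemma \ref{lem:cofree}, the inductive hypothesis applies to the outer terms of \eqref{eqn:isotropy}, since $Y^{hC}$ and $Y_{hC}$ are $p$-finite. So the first arrow of
\[
E^G=(E^C)^Q\to(E^C)^{hQ}\to(E^{hC})^{hQ}=E^{hG}
\]
is a $p$-adic equivalence. The second is one by the case $G=C$. The composite is the map of the statement.
\end{proof}

\subsection{Arbitrary finite groups}

The passage from a Sylow subgroup is by the usual transfer argument.

\begin{corollary}\label{cor:groups}
For $G$ a finite group and $X$ a $p$-finite space with $G$-action, there is a natural equivalence
\[
\bigoplus_{(K)}\sph\big[(X^{hK})_{hWK}\big]\simeq\sph[X]^{hG},
\]
the sum being over the conjugacy classes of $p$-subgroups. On $\pi_0$, the class of a point $x\in X^{hK}$ corresponds to the transfer from $K$ to $G$ of the element of $\pi_0\sph[X]^{hK}$ defined by $x$.
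\end{corollary}

\begin{proof}
Let $\mathcal P$ be the family of $p$-subgroups and put $E=\Sigma^\infty_G(E\mathcal P\times\Map(EG,X))_+$. The tom Dieck splitting \cite[V.9, V.11]{LMS} identifies the $p$-completion of $E^G$ with the left hand side, and gives the stated description on $\pi_0$.

Let $E'$ be the cofibre of $E/p\to F(EG_+,E/p)$, and let $P$ be a Sylow $p$-subgroup. Theorem \ref{thm:pgroup} gives $\pi_*^PE'=0$. The cardinality of $(G/P)^K$ is prime to $p$ for each $K\in\mathcal P$. Hence the element $[G/P]$ of the Burnside ring acts invertibly on $E/p$, as can be checked on geometric fixed points. It therefore acts invertibly on $F(EG_+,E/p)$ and on $E'$. Its action on $\pi_*^GE'$ factors through $\pi_*^PE'$, so $\pi_*^GE'=0$.
\end{proof}

\section{Simply connected spaces}\label{sect:sc}

Say that a $\pi$-finite space $B$ is \emph{good} if $\alpha_B$ is an equivalence for every local system of $p$-finite spaces on $B$. If the fibres of a map $f$ are good, then $\alpha_f$ is an equivalence on such local systems, since this can be checked fibrewise.

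\subsection{Reduction to coinduced local systems}

\begin{lemma}\label{lem:coinduced}
Let $B$ be a connected $\pi$-finite space, with base point $i:*\to B$. Suppose that, for each $p$-finite space $Z$, the map of local systems
\[
\alpha_i:\sph[i_*Z]\to i_*\sph[Z]
\]
admits a retraction. Then $B$ is good.
\end{lemma}

\begin{proof}
Since $\Gamma(B;i_*Z)=Z$, compatibility with composition shows that
\[
\sph[Z]\stackrel{\alpha_B}{\longrightarrow}\Gamma(B;\sph[i_*Z])\stackrel{\Gamma(B;\alpha_i)}{\longrightarrow}\Gamma(B;i_*\sph[Z])=\sph[Z]
\]
is the identity. The second arrow is thus a split epimorphism. By hypothesis it is also a split monomorphism, so it is an equivalence. Hence $\alpha_B$ is an equivalence for the local system $i_*Z$.

Now let $X$ be a local system of $m$-truncated $p$-finite spaces. Consider its cosimplicial resolution $X\to X^\bullet$, where $X^q=(i_*i^*)^{q+1}X$. Each $X^q$ is of the form $i_*Z$, with $Z$ $p$-finite and $m$-truncated. The resolution becomes split on applying $i^*$. As $B$ is connected and limits of local systems are formed fibrewise, it follows that $X\simeq\Tot X^\bullet$ and $\sph[X]\simeq\Tot\sph[X^\bullet]$.

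By Proposition \ref{prop:tot} and the first part of the proof,
\[
\sph[\Gamma(B;X)]\simeq\Tot\sph[\Gamma(B;X^\bullet)]\simeq\Tot\Gamma(B;\sph[X^\bullet])\simeq\Gamma(B;\sph[X]).
\]
By naturality, this composite is $\alpha_B$.
\end{proof}

\subsection{Postnikov induction}

\begin{theorem}\label{thm:sc}
Every simply connected $\pi$-finite space is good.
\end{theorem}

\begin{proof}
Suppose first that $B=K(\zed/l,n)$, with $l$ prime and $n\geq2$. The fibres of $i:*\to B$ are equivalent to $K(\zed/l,n-1)$. In each of three cases, the hypothesis of Lemma \ref{lem:coinduced} is checked.

If $l\neq p$, these fibres are mod $p$ acyclic. Both $Z$ and $\sph[Z]$ are $p$-complete, so the fibres of $\alpha_i$ identify with the identity of $\sph[Z]$. Thus $\alpha_i$ is an equivalence.

If $l=p$ and $n=2$, the fibres of $i$ are equivalent to $BC$. For a map whose fibres are finite groupoids, there is a norm transformation $i_!\to i_*$ from the left to the right adjoint of $i^*$; it is given on fibres by the usual norm \cite[Section I.1]{NS}. Let $i_t$ be its cofibre. The composite of maps of local systems
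\[
\sph[i_*Z]\stackrel{\alpha_i}{\longrightarrow}i_*\sph[Z]\to i_t\sph[Z]
\]
is given on fibres by the map of Proposition \ref{prop:Cp}, for the trivial action on $Z$. So it is an equivalence, and $\alpha_i$ admits a retraction.

If $l=p$ and $n\geq3$, the fibres of $i$ are good by induction on $n$, so that $\alpha_i$ is an equivalence.

Finally, let $B$ be any non-contractible simply connected $\pi$-finite space. Factoring out a subgroup of prime order of its top homotopy group gives a fibration $f:B\to B'$. Its fibre is some $K(\zed/l,n)$ with $n\geq2$, and $B'$ is simply connected. By induction on the product of the orders of the homotopy groups, $B'$ is good. For $X$ a local system of $p$-finite spaces, the fibres of $f_*X$ are $p$-finite. Hence $\alpha_B=\Gamma(B';\alpha_f)\circ\alpha_{B'}$ is an equivalence.
\end{proof}

\section{The main results}\label{sect:proofs}

\subsection{Sections of suspension spectra}

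\begin{proof}[Proof of Theorem \ref{THM:main}]
Let $G=\pi_1B$ and let $f:B\to BG$ be the canonical map. Its fibre is the universal cover of $B$, which is good by Theorem \ref{thm:sc}. Regard $Y=f_*X$ as a $p$-finite space with $G$-action. Then
\[
\Gamma(B;\sph[X])\simeq\Gamma(BG;f_*\sph[X])\simeq\sph[Y]^{hG}.
\]
For $K\leq G$, there is a $WK$-equivariant identification $Y^{hK}\simeq\Gamma(B_K;X)$. The result follows from Corollary \ref{cor:groups}.
\end{proof}

\begin{lemma}\label{lem:models}
Every local system of spaces on a connected $\pi$-finite space $B$ has a $p$-profinite model.
\end{lemma}

\begin{proof}
Let $I$ be the $\infty$-category of maps from $X$ to local systems of $p$-finite spaces. It is essentially small and has finite limits, so it is cofiltered. For a point $b:*\to B$, let $J$ be the $\infty$-category of maps from $X_b$ to $p$-finite spaces.

The functor $b^*:I\to J$ has the right adjoint $b_*$. Therefore the colimit of $H^n(X_{i,b})$ over $I^{\mathrm{op}}$ is the colimit of $H^n(Z)$ over $(X_b\to Z)\in J^{\mathrm{op}}$. This is $H^n(X_b)$, since $K(\field,n)$ is $p$-finite.
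\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:finite_type}]
By Lemma \ref{lem:limit}, applied to the fibres, $\sph[X]\simeq\lim_i\sph[X_i]$. The functor $\Gamma(B;-)$ commutes with limits, and the sum in Theorem \ref{THM:main} is finite and natural. This gives the formula.

Each space $Y_i=\Gamma(B_K;X_i)_{hWK}$ has finitely generated integral homology groups, since it is $\pi$-finite. So the homotopy groups of $\sph[Y_i]$ are finitely generated $\zed_p$-modules. Higher derived limits vanish on cofiltered systems of such modules, by compactness. Hence $\pi_n\lim_i\sph[Y_i]\cong\lim_i\pi_n\sph[Y_i]$. This is zero for $n<0$, and is $\lim_i\zed_p[\pi_0Y_i]$ for $n=0$.
\end{proof}

\subsection{Stable maps between $p$-finite spaces}

Let $B$ and $X$ be $p$-finite spaces, with $B$ connected. A \emph{span} from $B$ to $X$ is a diagram $B\leftarrow B'\to X$ in which $B'$ is a connected covering space of $B$. Spans are considered up to isomorphism of coverings and homotopy of the map to $X$. A span defines a map $\sph[B]\to\sph[B']\to\sph[X]$, the first arrow being the transfer.

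Theorem \ref{THM:main} for the constant local system $X$, with the description of $\pi_0$ in Corollary \ref{cor:groups}, gives the following.

\begin{corollary}\label{cor:spans}
The group $[\sph[B],\sph[X]]$ is the free $\zed_p$-module on the spans from $B$ to $X$.
\end{corollary}

Transfers are compatible with pullback. So the composite of the spans $X\leftarrow X'\to Y$ and $Y\leftarrow Y'\to Z$ is the sum of the spans given by the components of $X'\times_YY'$.

\begin{proof}[Proof of Theorem \ref{THM:rigidity}]
Let $X$ and $Y$ be connected $p$-finite spaces with equivalent suspension spectra. There are then mutually inverse maps between $\sph[X]$ and $\sph[Y]$. Expand both as linear combinations of spans.

The identity of $\sph[X]$ is one of the basis elements of Corollary \ref{cor:spans}. It must therefore occur in the composite of some pair of spans $X\leftarrow X'\to Y$ and $Y\leftarrow Y'\to X$. The corresponding component of $X'\times_YY'$ exhibits $X$ as a retract, up to homotopy, of the covering space $Y'$ of $Y$. Thus
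\[
|\pi_nX|\leq|\pi_nY'|\leq|\pi_nY|\qquad\text{for all }n\geq1.
\]
By symmetry, these are equalities. The maps $X\to Y'\to Y$ are injective on homotopy groups, so they are equivalences. This proves (1).

For (2), the space $K(A,n)$ is simply connected, so that spans from it to itself are simply homotopy classes of self-maps. These form the monoid $\End A$. For $A=\zed/p$, the monoid ring is $\zed_p\times\zed_p[\field^\times]\cong\zed_p^{\times p}$. The first factor corresponds to the constant map, which splits off the sphere. The spectrum $\Sigma^\infty K(\zed/p,n)$ is already $p$-complete, so its endomorphism ring is $\zed_p^{\times(p-1)}$, and the last assertion follows.
\end{proof}

\end{document}
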